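# Failure of the fractal Weyl law for open expanding maps and hyperbolic surfaces with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an open expanding map with infinitely many branches: the Bowen–Series map of a hyperbolic surface of infinite area with at least one cusp. Its trapped set is a Cantor set of dimension $\delta\in(1/2,1)$. The fractal Weyl law predicts that a wide enough strip contains about $T^{1+\delta}$ resonances of the Laplacian up to height $T$. We show that this prediction is false for every such surface. In every strip the number of resonances is $O(T^{1+\delta}(\log T)^{-\kappa+\varepsilon})$, with $\kappa=2(1-\delta)^2/(2\delta-1)$. The same saving holds for the Ruelle resonances of the transfer operator and for the growth of the Selberg zeta function. The proof bounds the number of resonances by the Hausdorff content of the trapped set, which is much smaller than the volume of its neighborhoods suggests.

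## 1 Introduction

A "fractal Weyl law" counts the long-lived resonances of an open chaotic system by the volume of a small neighborhood of its trapped set. Let $X$ be a hyperbolic surface of infinite area whose limit set has dimension $\delta$. The law predicts that for $R$ large enough

$$N_X(R,T):=\#\{s\in\mathrm{Res}(\Delta_X):\ \mathrm{Re}\,s\ge-R,\ |\mathrm{Im}\,s|\le T\}\asymp T^{1+\delta}.\tag{1.1}$$

We prove that (1.1) is false as soon as $X$ has a cusp. For every such surface, every $R$ and every $\varepsilon>0$,

$$N_X(R,T)=O\big(T^{1+\delta}(\log T)^{-\kappa+\varepsilon}\big),\qquad \kappa:=\frac{2(1-\delta)^2}{2\delta-1}>0.\tag{1.2}$$

Section 2 introduces the model, an iterated function scheme (I.F.S.) like those of Arnoldi, Faure and Weich [AFW], but with infinitely many branches for each cusp. Section 3 states the results. Theorem 3.1 gives the discrete spectrum of Ruelle resonances. Theorem 3.2 bounds their number and the Selberg zeta function. Theorem 3.3 is a precise form of (1.2), valid also in slowly widening strips. In Section 4 we show that every surface under consideration is coded by such an I.F.S. and deduce Theorem 3.3. Sections 5 to 7 contain the remaining proofs.

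The mechanism is as follows. After about $\log T$ iterations, the transfer operator at frequency $T$ factors, up to a small error, through the kernel $(z-\eta)^{-2s}$ with $z$ and $\eta$ near the trapped set $K$. On a rectangle $I\times J$ with $T|I||J|=M$, this kernel has rank $O(M)$ up to an error $e^{-M}$. Counting by volume amounts to using rectangles of a single shape, but all shapes are allowed. Any covering of $K$ by intervals $I$ that are not too short gives the rank bound

$$M^{1-\delta}\,T^\delta\sum|I|^\delta,$$

and we need $M\approx\log T$. A typical orbit of length $\log T$ climbs a cusp to height $H\approx(\log T)^{1/(2\delta-1)}$. Stopping each orbit during such an excursion gives a covering with $\sum|I|^\delta\approx H^{\delta-1}$. Since $2\delta-1<1$, this gain beats the loss $M^{1-\delta}$.

Fractal upper bounds go back to Sjöstrand [Sj]. They were proved for convex cocompact surfaces in [Zw1, GLZ], for open quantum maps in [NSZ], and for open partially expanding maps in [AFW]. Their sharpness is the fractal Weyl conjecture, which is supported by numerical work [LSZ, GLZ, AFW]; see the survey [Zw2]. The lower bounds known in strips [GZ2] are far below (1.1). Improved upper bounds are known for convex cocompact surfaces in strips close to the spectral gap [Na, Dy, Cu, So]. These are compatible with (1.1), which concerns wide strips. For surfaces with cusps, the closest work is by Naud, Pohl and Soares [NPS]. They proved $\log|Z(s)|=O(|s|^{\delta+\varepsilon})$ in strips for Hecke triangle groups, which gives $N_X=O(T^{1+\delta+\varepsilon})$ for their finite covers. To our knowledge, no non-elementary hyperbolic surface was known to violate (1.1).

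Several ingredients come from earlier work. The spaces of holomorphic functions on $1/T$-neighborhoods of $K$ are those of [GLZ]. The continuation by Hurwitz zeta functions is due to Mayer [Ma] and is used at high frequency in [NPS]. Iteration up to logarithmic time is used to count resonances in [Na]. The low rank of an oscillatory kernel on small rectangles is the principle behind butterfly algorithms [CDY]. Sullivan [Su] proved that these limit sets have zero $\delta$-dimensional Hausdorff measure (see also [MU]), and Proposition 6.2 is a quantitative form of that fact.

The method does not settle the conjecture for convex cocompact surfaces, whose limit sets have positive Hausdorff measure. We also do not prove that the exponent $\kappa$ is optimal.

## 2 The transfer operator

Throughout, $C$ and $c$ denote positive constants that depend only on the I.F.S. and on the exponent $A$ of Theorem 3.2. We write $a\asymp b$ if $cb\le a\le Cb$, and $B(z,r)$ for a Euclidean disc.

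### 2.1 Iterated function scheme with cusps

**Definition 2.1 ("I.F.S. with cusps").** Let $\mathcal S$ be a finite set with an involution $\alpha\mapsto\bar\alpha$ that has at least two orbits and at least one fixed point. Let $(D_\alpha)_{\alpha\in\mathcal S}$ be open discs centered on $\mathbb R$, with pairwise disjoint closures. For each $\alpha$ we are given a set of *letters* $\mathcal A_\alpha\subset\mathrm{PSL}_2\mathbb R$ of the following form.

- If $\bar\alpha\ne\alpha$, then $\mathcal A_\alpha=\{S_\alpha\}$, with $S_{\bar\alpha}=S_\alpha^{-1}$.
- If $\bar\alpha=\alpha$, we call $\alpha$ a *cusp*. Then $\mathcal A_\alpha=\{P_\alpha^n:n\in\mathbb Z\setminus\{0\}\}$, where $P_\alpha$ is parabolic with fixed point $p_\alpha\in D_\alpha$.

We require that

$$g\big((\mathbb C\cup\{\infty\})\setminus\overline{D_{\bar\alpha}}\big)\subset D_\alpha\qquad\text{for all }g\in\mathcal A_\alpha.\tag{2.1}$$

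Put $D=\bigcup D_\alpha$. A *word* of length $|w|=n$ is a product $w=g_1\cdots g_n$ with $g_k\in\mathcal A_{\alpha_k}$ and $\alpha_{k+1}\ne\bar\alpha_k$. Its domain is $U_w:=D\setminus D_{\bar\alpha_n}$, and $w(U_w)\subset D_{\alpha_1}$. The inverse of a word is a word, so $\eta_w:=w^{-1}(\infty)$ lies in $D_{\bar\alpha_n}\cap\mathbb R$. Since $w$ is a real Möbius map,

$$w'(z)=r_w\,(z-\eta_w)^{-2}\qquad\text{for some }r_w>0.\tag{2.2}$$

Hence $|w'|\asymp r_w$ on $U_w$, and $r_{vw}\asymp r_vr_w$ whenever $vw$ is a word. For the empty word we put $U_w=D$ and $r_w=1$.

At a cusp, write $P=P_\alpha$ and $p=p_\alpha$. There is a real $\omega\ne0$ such that, with $u=u(z):=1/(\omega(z-p))$,

$$P^nz=p+\frac1{\omega(n+u)},\qquad (P^n)'(z)=\frac{u^2}{(n+u)^2}.\tag{2.3}$$

For $z\in D\setminus D_\alpha$ we have $|u|\asymp1$. We also have $|n+u|\asymp|n|$, because $P^nz$ stays in the bounded set $D_\alpha$. Thus

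$$r_{P^n}\asymp n^{-2},\qquad |P^nz-p|\asymp|n|^{-1}.\tag{2.4}$$

In particular the sets $g(U_g)$, $g\in\mathcal A_\alpha$, all lie in one compact subset of $D_\alpha$. Let $d$ be the Poincaré distance in each disc, taken to be infinite between different discs. By the Schwarz–Pick lemma there is $\theta<1$ such that, for every letter $g$,

$$d(gz,gz')\le\theta\,d(z,z'),\qquad z,z'\in U_g.\tag{2.5}$$

### 2.2 Example with a Gauss map

Let $\omega>2$, $P_1(x)=x+\omega$ and $P_2(x)=x/(1-\omega x)$. Take $D_1=\{|z|>\omega/2\}\cup\{\infty\}$ and $D_2=\{|z|<2/\omega\}$. After a real Möbius change of variable sending $1$ to $\infty$, these data form an I.F.S. with two cusps. Infinite words correspond to the continued fractions

$$x=\cfrac{-1}{n_1\omega+\cfrac{-1}{n_2\omega+\cdots}},\qquad n_j\in\mathbb Z\setminus\{0\}.$$

The expanding map is therefore a Gauss map with digits restricted to $\omega\mathbb Z\setminus\{0\}$. The group $\langle P_1,P_2\rangle$ has index two in a Hecke triangle group. The associated surface is a sphere with two cusps and one funnel.

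### 2.3 The trapped set $K$

Let $\Gamma$ be the group generated by the letters. By (2.1) it is free and discrete, and each of its elements is a unique word. It is a finitely generated, non-elementary Fuchsian group of the second kind with parabolic elements.

The *trapped set* $K\subset D\cap\mathbb R$ is the limit set of $\Gamma$, that is, the set of accumulation points of $\Gamma(\infty)$. It is compact and meets every disc. Put $K_w:=w(K\cap U_w)$. By (2.1) and (2.4), $K\cap D_\alpha$ is the disjoint union of the sets $K_g$, $g\in\mathcal A_\alpha$, together with $p_\alpha$ if $\alpha$ is a cusp. So all but countably many $x\in K$ have a unique sequence of letters $g_1,g_2,\dots$ with $x\in K_{g_1\cdots g_n}$ for all $n$.

If $D_\beta\subset U_w$, the set $w(D_\beta)$ meets $K$ and has diameter at most $C\theta^{|w|}$, by (2.5). Applying this also to $g_n^{-1}\cdots g_2^{-1}$ gives, for $|w|=n\ge2$,

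$$d(wz,K)\le C\theta^n\quad(z\in U_w),\qquad d(\eta_w,K)\le C\theta^n.\tag{2.6}$$

We use the following classical facts.

**Proposition 2.2** [Be, Pa, Su, SV]**.** *The dimension $\delta:=\dim_HK$ satisfies $1/2<\delta<1$. There is a probability measure $\mu$ without atoms, with support $K$, such that $\mu(gE)=\int_E|g'|^\delta d\mu$ for all $g\in\Gamma$ and all Borel sets $E\subset K$. Moreover*

$$\mu([x-r,x+r])\ge c\,r^\delta\qquad(x\in K,\ 0<r\le1).\tag{2.7}$$

Inequality (2.7) follows from the global measure formula of [Su, SV]. That formula gives $\mu([x-r,x+r])\asymp r^\delta e^{(1-\delta)\varrho}$, where $\varrho\ge0$ is the depth in a cusp of the geodesic ray to $x$ at time $\log(1/r)$. From (2.2) we also get

$$\mu(K_w)\asymp r_w^\delta.\tag{2.8}$$

### 2.4 The transfer operator

For $Y\subset K$ and small $\hbar>0$, put $\Omega_\hbar(Y):=\{z\in D:d(z,Y)<\hbar\}$ and $\Omega_\hbar:=\Omega_\hbar(K)$. Let $\mathcal H_\hbar$ be the Hilbert space of square integrable holomorphic functions on $\Omega_\hbar$. By (2.5), each letter $g$ maps $\Omega_\hbar\cap U_g$ into $\Omega_{\theta\hbar}(K_g)$.

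**Definition 2.3.** For $\mathrm{Re}\,s>1/2$ the *transfer operator* on $\mathcal H_\hbar$ is

$$(\hat L_sf)(z):=\sum_{g\text{ letter},\ z\in U_g}g'(z)^s\,f(gz).\tag{2.9}$$

The power is defined with the branch of $\log g'$ that is real on $\mathbb R$.

This is the analogue, for infinitely many branches, of the adjoint of the Bowen–Series operator in [AFW, Section 4]. We will take $\hbar=1/T$ when $\mathrm{Im}\,s$ is close to $T$.

## 3 Main results

### 3.1 Discrete spectrum of Ruelle resonances

For $\mathrm{Re}\,s>\delta$ the Selberg zeta function is the absolutely convergent product

$$Z(s):=\prod_\gamma\prod_{m\ge0}\big(1-e^{-(s+m)\ell(\gamma)}\big).\tag{3.1}$$

Here $\gamma$ runs over the primitive hyperbolic conjugacy classes of $\Gamma$, and $\ell(\gamma)$ is the translation length.

**Theorem 3.1 ("Discrete spectrum").** *For small $\hbar$, the family $\hat L_s$ extends to a holomorphic family of trace class operators on $\mathcal H_\hbar$, for $s\in\mathbb C\setminus\frac12\mathbb Z$. Its nonzero eigenvalues, counted with multiplicity, do not depend on $\hbar$. They are called Ruelle resonances and are denoted $\mathrm{Res}(\hat L_s)$. Moreover $\det(1-\hat L_s)=Z(s)$.*

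Statements of this kind are known [Ma, FP, NPS]. We give a proof because we need the estimates it contains.

### 3.2 A logarithmic deficit in the fractal Weyl law

Define

$$\mathcal W(T):=T^\delta\,\frac{(\log\log T)^{b}}{(\log T)^{\kappa}},\qquad \kappa=\frac{2(1-\delta)^2}{2\delta-1},\qquad b=1+\frac{2\delta(1-\delta)}{2\delta-1}.\tag{3.2}$$

**Theorem 3.2 ("Deficit of Ruelle resonances").** *For every $A>0$ there are $C$ and $T_0$ with the following property. If $T\ge T_0$, $1\le R\le(\log T)^A$ and $|s-iT|\le R$, then*

$$\#\{\lambda\in\mathrm{Res}(\hat L_s):|\lambda|\ge1/\log T\}\le CR^{1-\delta}\,\mathcal W(T),\tag{3.3}$$

$$\log|Z(s)|\le CR^{2-\delta}\,\mathcal W(T).\tag{3.4}$$

### 3.3 Resonances of the Laplacian

By a *hyperbolic surface* we mean a complete, connected, oriented surface of curvature $-1$ whose fundamental group is finitely generated and not cyclic. Its resonances $\mathrm{Res}(\Delta_X)$ are the poles of the meromorphic continuation of $(\Delta_X-s(1-s))^{-1}$, counted with multiplicity.

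**Theorem 3.3 ("Failure of the fractal Weyl law").** *Let $X$ be a hyperbolic surface of infinite area with at least one cusp, and let $\delta$ be the dimension of its limit set. For every $A>0$ there are $C$ and $T_0$ such that, for $T\ge T_0$ and $1\le R\le(\log T)^A$,*

$$\#\{s\in\mathrm{Res}(\Delta_X):|s-iT|\le R\}\le CR^{2-\delta}\,\mathcal W(T),\tag{3.5}$$

$$N_X(R,T)\le CR^{1-\delta}\,T\,\mathcal W(T).\tag{3.6}$$

**Corollary 3.4.** *For such a surface, $N_X(R,T)=o(T^{1+\delta})$ for every fixed $R$. This remains true for $R=(\log T)^a$ whenever $a<2(1-\delta)/(2\delta-1)$. In particular, if $\delta<3/4$, the logarithmic region given by $R=C\log T$ contains only $o(T^{1+\delta})$ resonances, for every $C$.*

**Remarks.**

- The deficit is not caused by a deficit of volume. The number of intervals of length $r$ needed to cover $K$ is $\asymp r^{-\delta}$, with no logarithm. The upper bound is Lemma 6.1. The lower bound follows by taking shadows of orbit points in the counting theorem of [LP]. So counting by volume does predict (1.1).
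- In the example of Section 2.2, $\delta\to1/2$ as $\omega\to\infty$ [Be], so $\kappa\to\infty$. The law can therefore fail by an arbitrarily large power of $\log T$.
- The bounds (3.5) and (3.6) pass to orbifolds, in particular to Hecke triangle surfaces of infinite area. Indeed the resolvent of an orbifold is the restriction to invariant functions of the resolvent of a finite smooth Galois cover.

## 4 Bowen–Series maps for surfaces with cusps

### 4.1 Coding of the surface

**Lemma 4.1.** *Every hyperbolic surface of infinite area with at least one cusp is isometric to $\Gamma\backslash\mathbb H^2$ for the group $\Gamma$ of an I.F.S. with cusps.*

*Proof.* The convex core $X_0$ has nonempty geodesic boundary. Cut it into a disc along $m\ge2$ disjoint arcs, with one arc from each cusp to $\partial X_0$ and the others having both ends on $\partial X_0$. Replace each arc by the geodesic orthogonal to $\partial X_0$ in its homotopy class. These geodesics remain simple and disjoint, as one sees on the double of $X_0$. Prolong them through the funnels.

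Their complement lifts to a fundamental domain bounded by $2m$ complete geodesics. Two of these share an endpoint only when they are the two lifts of an arc going into a cusp. Their side pairing is then a parabolic element fixing that endpoint.

Conjugate the group so that $\infty$ is interior to a free side. The fundamental domain becomes the exterior of $2m$ half discs. Each side pairing maps the exterior of one disc onto the interior of its partner. A disjoint pair gives two discs $D_\alpha$ and $D_{\bar\alpha}$. For a tangent pair, let $D_\alpha$ be the disc whose diameter is the union of the two diameters. Then (2.1) holds. ∎

### 4.2 Selberg zeta function and proof of Theorem 3.3

We use two published results on hyperbolic surfaces of infinite area.

- The function $Z$ is meromorphic on $\mathbb C$. Its non-real zeros are the non-real resonances, with multiplicities [BJP].
- The number of resonances with $|s|\le r$ is $O(r^2)$ [GZ1].

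Let $s_0=2+iT$. By (3.1), $|Z(s_0)|\ge c$. The disc $|s-s_0|\le2R+4$ is contained in the disc $|s-iT|\le8R$. On the latter, (3.4) with $A+1$ in place of $A$ gives $\log|Z|\le CR^{2-\delta}\mathcal W(T)$. By Jensen's formula, $Z$ has at most $CR^{2-\delta}\mathcal W(T)$ zeros in $|s-s_0|\le R+2$. This proves (3.5).

All resonances satisfy $\mathrm{Re}\,s\le1$, and they are symmetric under conjugation. Those with $\mathrm{Re}\,s\ge-R$ and $|\mathrm{Im}\,s|\le T^{1/2}$ number $O(T)$. The region $|\mathrm{Re}\,s|\le R$, $T^{1/2}\le\mathrm{Im}\,s\le T$ is covered by $CT/R$ discs $|s-it|\le2R$ with $T^{1/2}\le t\le T$. We apply (3.5), with $A+1$ in place of $A$, to each of them. Since $\mathcal W(t)\le C\mathcal W(T)$, this gives (3.6). ∎

## 5 Proof of Theorem 3.1 about the discrete spectrum

We write $\sigma_1(\hat A)\ge\sigma_2(\hat A)\ge\cdots$ for the singular values of an operator $\hat A$; see Appendix A. For $Y\subset K$, let $\mathcal N(Y,r)$ be the least cardinality of an $r$-dense subset of $Y$.

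Near $K$ the Poincaré and Euclidean distances are comparable. Hence $|\mathrm{Im}\,z|\le C\hbar$ on $\Omega_\hbar$. We can also fix a small $c_0>0$ such that

- $B(z,4c_0\hbar)\subset\Omega_\hbar$ for all $z\in\Omega_{\theta\hbar}$;
- $B(x,c_0\hbar)\subset\Omega_{\theta\hbar}(\{x\})$ for all $x\in K$.

The mean value property then gives

$$|f|\le C\hbar^{-1}\|f\|\quad\text{on }B(z,3c_0\hbar),\qquad z\in\Omega_{\theta\hbar},\ f\in\mathcal H_\hbar.\tag{5.1}$$

### 5.1 Localized operators

**Lemma 5.1.** *Let $Y\subset K$, and let $\hat A$ be an operator on $\mathcal H_\hbar$ such that $\sup_{\Omega_\hbar}|\hat Af|\le a\sup_{\Omega_{\theta\hbar}(Y)}|f|$ for all $f$. Then*

$$\sigma_j(\hat A)\le Ca\hbar^{-1}\exp\big(-cj/\mathcal N(Y,\hbar)\big).$$

*Proof.* Cover $\Omega_{\theta\hbar}(Y)$ by $k\le C\mathcal N(Y,\hbar)$ discs $B(z_i,c_0\hbar)$ with centers in $\Omega_{\theta\hbar}$. Put $M=\lfloor(j-1)/k\rfloor$. The functions that vanish to order $M$ at every $z_i$ form a subspace of codimension less than $j$. For such a function, (5.1) and the Schwarz lemma give $|f|\le C3^{-M}\hbar^{-1}\|f\|$ on these discs. We conclude by (A.1). ∎

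### 5.2 Deep branches

Put $T=1/\hbar$ and let $Q_0\le Q\le T$, where $Q_0$ is a large constant. Call a letter *$Q$-small* if it is some $S_\alpha$, or some $P_\alpha^n$ with $|n|\le Q$. Write

$$\hat L_s=\hat L_s^{\le}+\hat L_s^{>},$$

where $\hat L_s^\le$ is the finite sum over the $Q$-small letters. Let $Y_Q$ be the union of the points $p_\alpha$ and of the sets $K_g$ for the remaining letters. By (2.4), $Y_Q$ lies within distance $C/Q$ of the points $p_\alpha$.

**Lemma 5.2.** *The operator $\hat L_s^>$ extends holomorphically to $s\in\mathbb C\setminus\frac12\mathbb Z$, and*

$$\sup_{\Omega_\hbar}|\hat L_s^>f|\le a(s)\sup_{\Omega_{\theta\hbar}(Y_Q)}|f|\tag{5.2}$$

*with $a(s)$ locally bounded. If $1\le R\le T/2$ and $|s-iT|\le R$, one can take $a(s)=T^{CR}$, and moreover*

$$\sum_{g\ Q\text{-small},\ z\in U_g}|g'(z)^s|\le Q^{6R}\qquad(z\in\Omega_\hbar).\tag{5.3}$$

*Proof.* Assume first that $|s-iT|\le R$. By (2.2), $|\mathrm{Im}\log g'(z)|\le C\hbar$ on $\Omega_\hbar\cap U_g$, so $|g'(z)^s|\le C|g'(z)|^{\mathrm{Re}\,s}$. With (2.4) this gives (5.3). It also bounds the contribution of the letters $P^n$ with $Q<|n|\le CT$ by the right side of (5.2), with $a(s)=T^{CR}$.

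It remains to treat the tail at each cusp. Use the notation of (2.3) and put $n_0=\lceil4T/(c_0|\omega|)\rceil$. We may assume that $c_0|\omega|\le1$, so $n_0>Q$. Expand $f(z)=\sum_kf_k(z-p)^k$, where

$$|f_k|\le(c_0\hbar)^{-k}\sup_{B(p,c_0\hbar)}|f|.$$

For $\mathrm{Re}\,s>1/2$, formula (2.3) gives

$$\sum_{|n|\ge n_0}(P^n)'(z)^sf(P^nz)=(u^2)^s\sum_{k\ge0}f_k\,\omega^{-k}\big[\zeta(2s+k,n_0+u)+(-1)^k\zeta(2s+k,n_0-u)\big],\tag{5.4}$$

where $\zeta(y,v)=\sum_{j\ge0}(v+j)^{-y}$ is the Hurwitz zeta function. The right side defines the continuation. We claim that, for $y=2s+k$ and $v=n_0\pm u$,

$$|\zeta(y,v)|\le T^{CR}(n_0/2)^{-k}.\tag{5.5}$$

For $t\ge0$ we have $|v+t|\ge n_0/2+t$ and $|\arg(v+t)|\le C/T$. Hence $|(v+t)^{-y}|\le C|v+t|^{-\mathrm{Re}\,y}$. If $k\ge2R+2$, then $\mathrm{Re}\,y\ge2$, and (5.5) follows by summing the series.

If $k<2R+2$, it suffices to prove $|\zeta(y,v)|\le T^{CR}$. We use the Euler–Maclaurin formula with $J=\lceil R\rceil+1$:

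$$\zeta(y,v)=\frac{v^{1-y}}{y-1}+\frac{v^{-y}}2+\sum_{j=1}^J\frac{B_{2j}}{(2j)!}(y)_{2j-1}v^{1-y-2j}-(y)_{2J}\int_0^\infty\frac{B_{2J}(\{t\})}{(2J)!}(v+t)^{-y-2J}dt.$$

Here $(y)_m=y(y+1)\cdots(y+m-1)$, and the Bernoulli polynomials satisfy $|B_{2j}(t)|\le(2j)!$ on $[0,1]$. We have $|y-1|\ge T$, $|y|+2J\le CT$, $|v|\asymp T$ and $\mathrm{Re}\,y+2J\ge2$. So each term is at most $T^{CR}$, which proves (5.5).

Since $|(u^2)^s|\le C^R$ and $c_0\hbar|\omega|n_0/2\ge2$, the series (5.4) is bounded by $T^{CR}\sup_{B(p,c_0\hbar)}|f|$. This proves (5.2) for $|s-iT|\le R$. For $s$ in a compact subset of $\mathbb C\setminus\frac12\mathbb Z$, the same two estimates hold with constants depending on that subset and on $\hbar$. So (5.4) converges locally uniformly there. ∎

### 5.3 Traces

By Lemmas 5.1 and 5.2, the singular values of $\hat L_s$ decay exponentially, locally uniformly in $s$. So $\hat L_s$ is a holomorphic family of trace class operators.

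Let $\mathrm{Re}\,s>1/2$. Then $\hat L_s^n$ is the sum, over words of length $n$, of the operators $f\mapsto 1_{U_w}\,(w')^s\,f\circ w$. The sum converges in trace norm by Lemma 5.1 and (2.4).

Such an operator has trace zero unless $\alpha_1\ne\bar\alpha_n$. In that case $w$ has a unique fixed point $x_w$ in $D_{\alpha_1}$. It lies in $K$, and $w'(x_w)=e^{-\ell(w)}$. The components of $\Omega_\hbar$ are simply connected, and only the one containing $x_w$ contributes to the trace. The holomorphic fixed point formula [Ru; Bo, Chapter 15] gives

$$\mathrm{Tr}\,\hat L_s^n=\sum_{|w|=n,\ \alpha_1\ne\bar\alpha_n}\frac{e^{-s\ell(w)}}{1-e^{-\ell(w)}}.$$

This does not depend on $\hbar$. By analytic continuation in $s$, neither does $\det(1-z\hat L_s)$, and hence neither does the nonzero spectrum.

The words in this sum, taken up to cyclic permutation, are in bijection with the hyperbolic conjugacy classes of $\Gamma$. Inserting the traces in $\det(1-\hat L_s)=\exp(-\sum_n\mathrm{Tr}\,\hat L_s^n/n)$ gives (3.1) for large $\mathrm{Re}\,s$. The identity extends by analytic continuation. ∎

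## 6 Coverings of the trapped set $K$

### 6.1 Intervals of equal length

Let $Y^r$ denote the closed $r$-neighborhood of $Y$ in $\mathbb R$.

**Lemma 6.1.** *For $Y\subset K$ and $0<r\le1$ we have $\mathcal N(Y,r)\le Cr^{-\delta}\mu(Y^r)$. In particular*

$$\mathcal N(K,r)\le Cr^{-\delta},\qquad \mathcal N(Y_Q,\hbar)\le C\hbar^{-\delta}Q^{1-2\delta}\quad(Q\le1/\hbar).$$

*Proof.* A maximal $r$-separated subset of $Y$ is $r$-dense. The intervals of radius $r/3$ around its points are disjoint and lie in $Y^r$, so the first bound follows from (2.7). For the last bound, (2.4) and (2.8) give

$$\mu([p_\alpha-C/Q,\,p_\alpha+C/Q])\le C\sum_{n\ge cQ}n^{-2\delta}\le CQ^{1-2\delta}.\qquad∎$$

### 6.2 Intervals adapted to cusp excursions

With intervals of variable length one can do much better.

**Proposition 6.2.** *Let $\rho>0$ be small and put $\ell=\log(1/\rho)$. Then $K$ is covered by finitely many intervals $[x_i-\rho_i,x_i+\rho_i]$, with $x_i\in K$ and $\rho\le\rho_i\le1/\ell$, such that*

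$$\sum_i\rho_i^\delta\le C\Big(\frac{\ell}{\log\ell}\Big)^{-\frac{1-\delta}{2\delta-1}}.\tag{6.1}$$

*Proof.* Fix a cusp $\alpha$, with generator $P$ and fixed point $p$. Define $n$ and $H$ by

$$n=\lfloor c_1\ell\rfloor,\qquad H^{2\delta-1}=c_2\,\ell/\log\ell.$$

The small constants $c_1$ and $c_2$ are chosen below, in this order. Call a letter *deep* if it is $P^j$ with $j\ge H$, and let $E=\bigcup_{j\ge H}K_{P^j}$.

Let $w$ be a word, possibly empty, with $D_\alpha\subset U_w$. Then $w(E)$ is the set of points of $K_w$ whose next letter is deep. By (2.2), (2.4) and (2.8),

$$w(E)\subset\big[w(p)-Cr_w/H,\ w(p)+Cr_w/H\big],\qquad \mu(w(E))\asymp r_w^\delta H^{1-2\delta}.\tag{6.2}$$

*Step 1: the first deep excursion.* Let $\mathcal F$ be the set of words $w$ with no deep letter such that $|w|<n$, $D_\alpha\subset U_w$ and $r_w\ge\rho^{1/2}$. The sets $w(E)$, $w\in\mathcal F$, are disjoint, because $w$ is the prefix preceding the first deep letter. By (6.2), $\sum_{\mathcal F}r_w^\delta\le CH^{2\delta-1}$. In particular $\mathcal F$ is finite.

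Let $I_w$ be the interval with center $w(p)$ and radius $\rho_w=C_1r_w/H$. For small $\rho$ we have $r_w/H\ge\rho$. So we can choose $C_1\ge1$ such that $I_w$ contains the closed $\rho$-neighborhood of $w(E)$. Since $2\delta-1<1$, we have $\rho_w\le C/H\le1/\ell$ for small $\rho$. Moreover

$$\sum_{w\in\mathcal F}\rho_w^\delta\le CH^{-\delta}H^{2\delta-1}=CH^{\delta-1}.\tag{6.3}$$

*Step 2: the remaining points have small measure.* Almost every point outside $\bigcup_{\mathcal F}w(E)$ is of one of two types:

1. some prefix $w$ with $|w|<n$ has $r_w<\rho^{1/2}$;
2. none of its first $n$ letters is deep.

For the first type, put $\epsilon=(2\delta-1)/4$. Then $2(\delta-\epsilon)>1$, so $\sum_gr_g^{\delta-\epsilon}<\infty$ by (2.4). Hence $\sum_{|w|=k}r_w^{\delta-\epsilon}\le C_2^k$ for some $C_2\ge2$. By (2.8), the points of the first type have measure at most

$$C\rho^{\epsilon/2}\sum_{k<n}C_2^k\le C\rho^{\epsilon/4},$$

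provided $c_1\le\epsilon/(4\log C_2)$.

For the second type, condition on a prefix $w$. If $D_\alpha\subset U_w$, the next letter is deep with probability at least $cH^{1-2\delta}$, by (6.2) and (2.8). Otherwise $w$ ends with a power of $P$. The next letter $g$ is then not a power of $P$, so $D_\alpha\subset U_{wg}$. In both cases one of the next two letters is deep with probability at least $cH^{1-2\delta}$. So the points of the second type have measure at most

$$(1-cH^{1-2\delta})^{\lfloor n/2\rfloor}\le\ell^{-cc_1/(3c_2)}\le\ell^{-1/(2\delta-1)}\le H^{-1},$$

provided $c_2$ is small enough.

*Step 3: conclusion.* Let $Y=K\setminus\bigcup_{\mathcal F}I_w$. Its neighborhood $Y^\rho$ meets none of the sets $w(E)$, so $\mu(Y^\rho)\le C/H$ by Step 2. By Lemma 6.1, $Y$ is covered by at most $C\rho^{-\delta}/H$ intervals of radius $\rho$ centered in $K$. They contribute at most $C/H\le CH^{\delta-1}$ to the sum. Together with (6.3), this gives (6.1). ∎

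## 7 Proof of Theorem 3.2 about the fractal Weyl law

Let $T$ be large, $\hbar=1/T$, $1\le R\le(\log T)^A$ and $|s-iT|\le R$. We drop the index $s$ from the operators. Define $Q$ and $N$ by

$$Q^{2\delta-1}=(\log T)^{A+\kappa+5},\qquad N=\lceil C_3\log T\rceil.\tag{7.1}$$

By (2.6), we can fix $C_3\ge1$ so large that every word of length $N$ satisfies

$$w(U_w)\subset\Omega_{\theta\hbar},\qquad \mathrm{dist}(\eta_w,K\cap D_{\bar\alpha_N})\le\hbar.\tag{7.2}$$

### 7.1 Rank estimate from an arbitrary covering

**Proposition 7.1.** *We have $\|(\hat L^\le)^N\|\le Q^{7RN}$. Let $M\ge1$ be an integer. Suppose that $K$ is covered by finitely many intervals $[x_i-\rho_i,x_i+\rho_i]$ with $x_i\in K$ and $M/T\le\rho_i\le c$. Then*

$$\sigma_j\big((\hat L^\le)^N\big)\le Q^{7RN}e^{-M}\qquad\text{for }j>CM^{1-\delta}T^\delta\sum_i\rho_i^\delta.$$

*Proof.* We have $(\hat L^\le)^Nf(z)=\sum_ww'(z)^sf(wz)$. The sum runs over the words of length $N$ with $Q$-small letters such that $z\in U_w$. By (5.3) and the chain rule,

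$$\sum_w|w'(z)^s|\le Q^{6RN}\qquad(z\in\Omega_\hbar).\tag{7.3}$$

By (7.2) and (5.1), $|f\circ w|\le CT\|f\|$ on all of $U_w$. Since $N\ge\log T$ and $Q$ is large, the norm bound follows.

The discs $B_i=B(x_i,C_4\rho_i)$ cover $\Omega_\hbar$ if $C_4$ is large. Fix $i$, and let $D_\beta$ be the disc that contains $x_i$. Since $\rho_i\le c$, the tripled disc $3B_i$ lies in $D_\beta$. For real $\eta\in D\setminus D_\beta$ put

$$e_\eta(z):=\exp\Big(-2s\int_{x_i}^z\frac{dz'}{z'-\eta}\Big),\qquad z\in D_\beta.$$

By (2.2), $w'(z)^s=w'(x_i)^s\,e_{\eta_w}(z)$. On $\Omega_\hbar\cap D_\beta$ the integral is bounded and has imaginary part $O(\hbar)$. So $|e_\eta|\le C^R$ there.

Let $t_i=M/(T\rho_i)$, which lies in $[\hbar,1]$. By Lemma 6.1, there is a $t_i$-dense subset $E_i$ of $K\setminus D_\beta$ with at most $Ct_i^{-\delta}$ points. By (7.2), for each word $w$ in the sum we can choose $\eta(w)\in E_i$ with $|\eta(w)-\eta_w|\le2t_i$. For $z\in3B_i$, the exponents of $e_{\eta_w}(z)$ and $e_{\eta(w)}(z)$ differ by at most

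$$C|s|\,|z-x_i|\,|\eta_w-\eta(w)|\le CT\rho_it_i\le C_5M.$$

Hence the function

$$F_w:=\frac{e_{\eta_w}}{e_{\eta(w)}}\cdot(f\circ w)$$

is holomorphic on $3B_i$ and bounded there by $CTe^{C_5M}\|f\|$. Let $\tilde F_w$ be its Taylor polynomial at $x_i$ of degree less than $M'=\lceil(C_5+1)M\rceil$. By Cauchy's estimates,

$$|F_w-\tilde F_w|\le CTe^{-M}\|f\|\quad\text{on }B_i.$$

Define a linear map $\Pi_i$ by

$$\Pi_if:=\sum_ww'(x_i)^s\,e_{\eta(w)}\,\tilde F_w.$$

Its range lies in the span of the functions $e_\eta(z)(z-x_i)^m$ with $\eta\in E_i$ and $m<M'$. Therefore

$$\mathrm{rank}\,\Pi_i\le M'\,\#E_i\le CM^{1-\delta}T^\delta\rho_i^\delta.$$

By (7.3), on $\Omega_\hbar\cap B_i$ we have

$$|(\hat L^\le)^Nf-\Pi_if|\le C^RT\,Q^{6RN}e^{-M}\|f\|.$$

So $(\hat L^\le)^N$ has norm at most $Q^{7RN}e^{-M}$ on $\bigcap_i\ker\Pi_i$. We conclude by (A.1). ∎

### 7.2 Singular values of $\hat L^N$

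Take $M=\lceil11RN\log Q\rceil$, so that $M\asymp R\log T\log\log T$. We apply Proposition 7.1 to the covering given by Proposition 6.2 with $\rho=M/T$. Then $\ell\asymp\log T$, and

$$M^{1-\delta}T^\delta\sum_i\rho_i^\delta\le CR^{1-\delta}T^\delta(\log T\log\log T)^{1-\delta}\Big(\frac{\log T}{\log\log T}\Big)^{-\frac{1-\delta}{2\delta-1}}=\frac{CR^{1-\delta}\mathcal W(T)}{\log\log T}.$$

The last equality is the definition (3.2) of $\kappa$ and $b$. We obtain

$$\sigma_j\big((\hat L^\le)^N\big)\le Q^{-4RN}\qquad\text{for }j>CR^{1-\delta}\mathcal W(T)/\log\log T.\tag{7.4}$$

Next we restore the deep branches. By Lemmas 5.1, 5.2 and 6.1, the norms of $\hat L^\le$ and $\hat L^>$ are at most $T^{CR}$, and

$$\sigma_j(\hat L^>)\le T^{CR}\exp\big(-cjT^{-\delta}Q^{2\delta-1}\big),\qquad \sigma_j(\hat L)\le T^{CR}\exp\big(-cjT^{-\delta}\big).\tag{7.5}$$

So $\sigma_{k_1+1}(\hat L^>)\le e^{-R(\log T)^3}$ for $k_1=\lceil CR(\log T)^3T^\delta Q^{1-2\delta}\rceil$. By (7.1),

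$$Nk_1\log T\le CT^\delta(\log T)^{-\kappa}.\tag{7.6}$$

We apply Lemma A.1 to $\hat L=\hat L^\le+\hat L^>$. Its error term is at most $NT^{CRN}e^{-R(\log T)^3}$, which is less than $Q^{-4RN}$ for large $T$. Put

$$k:=\big\lceil C_6R^{1-\delta}\mathcal W(T)/\log\log T\big\rceil,$$

with $C_6$ large. By (7.6) we have $Nk_1\log T\le k$. Proposition 7.1 and (7.4) now give

$$\sigma_j(\hat L^N)\le\begin{cases}T^{CRN}&\text{for all }j,\\ Q^{8RN}&\text{for }j>Nk_1,\\ Q^{-3RN}&\text{for }j>k.\end{cases}\tag{7.7}$$

### 7.3 Weyl law

Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $\hat L$, in order of decreasing modulus. We apply Weyl's inequality (A.2) to $\hat L^N$, take logarithms and divide by $N$. With (7.7) this gives

$$\sum_{i\le j}\log|\lambda_i|\le CR\,Nk_1\log T+8Rk\log Q-3R\,(j-k)_+\log Q.$$

The first term is at most $CRk$, which is less than $Rk\log Q$ for large $T$. Hence

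$$\sum_{i\le j}\log|\lambda_i|\le R\log Q\,\big(9k-3(j-k)_+\big)\qquad\text{for all }j.\tag{7.8}$$

For $j\ge6k$ the right side is at most $-jR\log Q$. Therefore

$$|\lambda_j|\le Q^{-R}\le Q^{-1}<1/\log T\qquad(j\ge6k).\tag{7.9}$$

This proves (3.3).

To prove (3.4), we bound $\sum_j\log(1+|\lambda_j|)$ in three ranges.

- By (7.8), $\sum_j\log_+|\lambda_j|\le9Rk\log Q$. So the indices $j<6k$ contribute at most $CRk\log Q$.
- The second bound in (7.5) and (A.2) give $|\lambda_j|\le T^{CR}\exp(-cjT^{-\delta}/2)$. So the indices $j>j_0:=C_7RT^\delta\log T$ contribute at most $1$, if $C_7$ is large.
- By (7.9), the indices $6k\le j\le j_0$ contribute at most $j_0/Q$. Since $Q\ge(\log T)^{A+\kappa+5}$, this is at most $CT^\delta(\log T)^{-\kappa}\le Ck$.

Finally $\log Q\le C\log\log T$. By Theorem 3.1 and (A.3),

$$\log|Z(s)|\le\sum_j\log(1+|\lambda_j|)\le CRk\log\log T\le CR^{2-\delta}\mathcal W(T).$$

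This completes the proof of Theorem 3.2. ∎

## Appendix A. General lemmas on singular values

Let $\hat A$ be a compact operator on a Hilbert space, with eigenvalues $\lambda_j$ listed with multiplicity in order of decreasing modulus. We use the following standard facts [Si, Chapters 1 and 3]:

$$\sigma_j(\hat A)=\min_{\mathrm{codim}\,V<j}\|\hat A|_V\|=\min_{\mathrm{rank}\,\hat B<j}\|\hat A-\hat B\|,\tag{A.1}$$

$$\prod_{i\le j}|\lambda_i|\le\prod_{i\le j}\sigma_i(\hat A),\tag{A.2}$$

$$\det(1-\hat A)=\prod_j(1-\lambda_j)\qquad\text{if }\hat A\text{ is trace class}.\tag{A.3}$$

**Lemma A.1.** *Let $\hat A_0$ and $\hat A_1$ be compact operators of norm at most $a$. Then, for all $j,k,N\ge1$,*

$$\sigma_{j+Nk}\big((\hat A_0+\hat A_1)^N\big)\le\sigma_j(\hat A_0^N)+N(2a)^{N-1}\sigma_{k+1}(\hat A_1).$$

*Proof.* By (A.1), write $\hat A_1=\hat B+\hat E$ with $\mathrm{rank}\,\hat B\le k$ and $\|\hat E\|=\sigma_{k+1}(\hat A_1)\le a$. We use twice the identity

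$$\hat U^N-\hat V^N=\sum_{m<N}\hat U^m(\hat U-\hat V)\hat V^{N-1-m}.$$

It shows that $(\hat A_0+\hat A_1)^N-(\hat A_0+\hat E)^N$ has rank at most $Nk$. It also shows that $(\hat A_0+\hat E)^N-\hat A_0^N$ has norm at most $N(2a)^{N-1}\|\hat E\|$. The claim follows from (A.1). ∎
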